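\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\B}{Ball}
\newcommand{\Ot}{\widetilde{O}}

\title{Decremental Approximate Distances in Near-Linear Time\\ Via Splitting Subemulators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized distance oracle for weighted undirected graphs under edge deletions. On a graph with $n$ vertices and $m$ edges it has $m\poly(\log n)$ total update time, $\poly(\log n)$ query time, and stretch $(\log n)^{O(\log\log n)}$. It works against an adaptive adversary, even one that sees all past random choices. To our knowledge, every published decremental oracle with stretch $n^{o(1)}$ and polylogarithmic query time needs superpolylogarithmic amortized time per deletion. More generally, total time $m^{1+1/k}\poly(\log n)$ gives stretch $(\log n)^{O(\log k)}$. The previous bound against an adaptive adversary was $2^{\poly(k)}$.

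The starting point is the subemulator hierarchy of Andoni, Stein and Zhong (STOC'20), which shrinks a graph doubly exponentially and so has $O(\log\log n)$ levels. We introduce \emph{splitting subemulators}, whose vertices are clusters and whose edges record large intersections of clusters. They change only by edge deletions and vertex splits, and their size over the entire update sequence is smaller than the input by a factor that we can choose.
\end{abstract}

\section{Introduction}
A decremental distance oracle maintains an undirected weighted graph while edges are deleted, and answers distance queries between arbitrary pairs of vertices. It has \emph{stretch} $S$ if each answer lies between the true distance and $S$ times the true distance. Its cost is measured by the query time and by the \emph{total update time}, which includes preprocessing and all deletions. The problem has been studied since the work of Even and Shiloach~\cite{es81}.

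When the deletions are fixed in advance (an \emph{oblivious} adversary), a line of work including~\cite{rz04,hkn14,che18,ln22} obtained stretch $O(k)$ in total time $mn^{1/k+o(1)}$. When the deletions may depend on earlier answers (an \emph{adaptive} adversary), the known oracles with total time $m^{1+o(1)}$ are those of~\cite{chu21,bps21,kmp24,hls24} and their relatives. In both settings, the $n^{o(1)}$ overhead is superpolylogarithmic.

The situation is different for insertions. Forster, Nazari and Probst Gutenberg~\cite{fnp23} gave an incremental oracle whose stretch and amortized update time are both polylogarithmic. This leaves a basic question about deletions.

\begin{question}\label{q:main}
Is there a decremental distance oracle with stretch $n^{o(1)}$, query time $\poly(\log n)$ and total update time $m\poly(\log n)$? Can it withstand an adaptive adversary?
\end{question}

We show that the answer to both parts is yes, with stretch $2^{O((\log\log n)^2)}$.

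\subsection{Our Results and Comparison with Earlier Approaches}
The input is a simple undirected graph $G$ with $n$ vertices, $m$ edges, no isolated vertices, and integer weights between $1$ and $\poly(n)$. The notation $\Ot(\cdot)$ hides factors polynomial in $\log n$.

\begin{theorem}[Decremental distance oracle, restatement of Theorem~\ref{thm:oracle}]\label{thm:intro}
For every $k\in[2,\log n]$ there is a randomized decremental distance oracle with stretch $(\log n)^{O(\log k)}$, total update time $\Ot(m^{1+1/k})$ and query time $\poly(\log n)$. With high probability these guarantees hold throughout the execution, against an adversary that sees all past random choices.
\end{theorem}

Taking $k=\log n$ gives total time $\Ot(m)$ and stretch $(\log n)^{O(\log\log n)}$, which answers Question~\ref{q:main}.

\paragraph{Oracles for adaptive adversaries.}
Chuzhoy~\cite{chu21} obtained stretch $(\log m)^{2^{O(k)}}$ with total time $m^{1+O(1/k)}(\log m)^{O(k^2)}$. Bernstein, Probst Gutenberg and Saranurak~\cite{bps21} obtained stretch $m^{o(1)}$ with total time $m^{1+o(1)}$. Kyng, Meierhans and Probst Gutenberg~\cite{kmp24} gave a fully dynamic oracle with subpolynomial stretch and update time. The best trade-off we know of is due to Haeupler, Long and Saranurak~\cite{hls24}: stretch $2^{\poly(k)}$ with update time $n^{1/k}$, for $k$ up to a small power of $\log n$. The stretch in Theorem~\ref{thm:intro} is smaller than this once $k$ exceeds a fixed power of $\log\log n$. The theorem also covers the range up to $k=\log n$, where the overhead becomes polylogarithmic.

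The oracle of~\cite{hls24} remains stronger in other respects. It is deterministic and fully dynamic, it reports paths, and its stretch is constant for constant $k$. Ours is Monte Carlo and amortized, and it reports distances only. We also do not reach polylogarithmic stretch with polylogarithmic update time.

\paragraph{Subemulators.}
For their parallel shortest path algorithm, Andoni, Stein and Zhong~\cite{asz20} map every vertex to a leader among its $b$ nearest vertices, and build a graph on the leaders that approximates their distances. They call this graph a subemulator. It has about $b$ times fewer vertices and costs $\poly(b)$ per vertex to compute. Since the graph has shrunk, the next level can afford a polynomially larger $b$, so $O(\log\log n)$ levels suffice. This schedule goes back to~\cite{asswz18}.

The incremental oracle of~\cite{fnp23} is based on this hierarchy. Related vertex sparsifiers appear in the fully dynamic oracles of~\cite{fgns23,kmp24}, where the work per update is superpolylogarithmic. We give a version of the subemulator for which the doubly exponential schedule survives adaptive deletions.

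\begin{theorem}[Splitting subemulator, informal version of Theorem~\ref{thm:sub}]
Let $H$ be a graph of total size $M$ that undergoes edge deletions and vertex splits, and let $b\geq1$. In total time $\Ot(Mb^3)$ one can maintain a graph $H'$ of total size $\Ot(M/b)$ that undergoes the same kinds of updates. A distance query in $H$ reduces to one distance query in $H'$, with a polylogarithmic loss in stretch.
\end{theorem}

\subsection{Our Techniques}
\subsubsection{Splitting Subemulator}
The static construction meets two obstacles under deletions. An adversary who knows a leader can cut it off cheaply, forcing new leaders to be created again and again. Also, the construction reduces the number of vertices but not the number of edges, so the next level may receive as many updates as the current one and cannot afford a larger $b$.

We let leaders be \emph{clusters} of small diameter. We maintain polylogarithmically many partitions, which are only ever refined, such that every path with $O(b)$ edges lies in a cluster of diameter comparable to its weight. Two clusters are joined by one edge for every $b$ units of volume in their intersection. Each unit of volume belongs to few pairs of clusters, so there are only $\Ot(M/b)$ edges. When a cluster breaks in two, its intersections are divided between the two parts. The subemulator therefore undergoes a vertex split and never needs a new edge.

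To see that distances are preserved, cut a shortest path into segments of about $b$ edges, and cover every two consecutive segments by a cluster. Consecutive clusters share an entire segment, so they are adjacent in the subemulator.

Neighborhood covers maintained by cluster splitting were used by Chuzhoy~\cite{chu21}, and vertex splits are a standard update in dynamic sparsifier hierarchies~\cite{ckl22,kmp24}. What the intersection rule adds is a reduction in the total size over time. This lets $b$ grow from level to level.

\subsubsection{Padded Partitions}
It remains to maintain the partitions with overhead polynomial in $b$ and $\log n$. We carve balls of geometrically distributed radius, as in Bartal's decomposition~\cite{bar96} and its decremental versions~\cite{cz20,fgh21}. Each radius is drawn at the moment it is used, so an adaptive adversary cannot exploit it. The vulnerable part of those decremental algorithms is the random center from which the diameter of a cluster is monitored.

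We replace the center by a large core of small diameter, following the robust cores and congestion balancing of~\cite{bps20,bps21}. Those cores come from an expander embedded in the graph. Here we instead reweight the cluster until most of it \emph{is} an expander. We repeatedly compute an expander decomposition~\cite{sw19} and double the multiplicities of the edges between its parts. If a giant part appears, expander pruning turns it into a core that survives many updates. If we double too many times, then no small-radius ball contains most of the cluster, and we may carve anywhere.

\section{Preliminaries}
Graphs are undirected and may have parallel edges, but no loops. Every edge has two \emph{ends}, each attached to a vertex. The volume $\vol_H(S)$ is the number of ends attached to vertices of $S$. We write $H[S]$ for an induced subgraph and $\B_H(v,d)$ for the set of vertices within distance $d$ of $v$. The set $\B_H^{(h)}(v,d)$ consists of the vertices reachable from $v$ by a path with at most $h$ edges and weight at most $d$.

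Logarithms are base two. We assume that $n$ is larger than a suitable constant, and put
\[
N=n^6,\qquad J=\lceil\log_{1.1}N\rceil+1 .
\]
Fix a large constant $c$. \emph{With high probability} means with probability $1-N^{-c+O(1)}$, where the $O(1)$ does not depend on $c$. The adversary may choose each update as a function of everything that has happened, including all random bits drawn so far.

An unweighted graph is a \emph{$\phi$-expander} if every vertex set $S$ has at least $\phi\min\{\vol(S),\vol(V\setminus S)\}$ outgoing edges. The usual ball-growing argument shows that in a $\phi$-expander with $s$ edges, any two non-isolated vertices are at distance $O(\phi^{-1}\log(2s))$. We use two results of Saranurak and Wang.

\begin{lemma}[Expander decomposition~{\cite[Theorem 1.2]{sw19}}]\label{lem:dec}
There is $\zeta=\poly(\log N)$, $\zeta\ge 1$, with the following property. Given $\phi\in(0,1)$ and an unweighted graph with $s\leq2N$ edges, a randomized algorithm partitions the vertices in time $\Ot(s/\phi)$. With probability at least $1-N^{-c}$, every part induces a $\phi$-expander and at most $\zeta\phi s$ edges join different parts.
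\end{lemma}
The error probability in~\cite{sw19} is inverse polynomial in $s$. As usual, it becomes inverse polynomial in $N$ when the cut-matching game is played for $\Theta(\log^2N)$ rounds, which replaces $\log s$ by $\log N$ in the bounds.

\begin{lemma}[Expander pruning~{\cite[Theorem 1.3]{sw19}}]\label{lem:prune}
Let a $\phi$-expander with $s$ edges undergo an online sequence of $t\leq\phi s/10$ edge deletions. A deterministic algorithm maintains a growing vertex set $P$ in total time $O(t\phi^{-2}\log s)$. At all times $P$ is incident to at most $8t/\phi$ of the remaining edges, and the remaining graph induced on $V\setminus P$ is a $\phi/6$-expander.
\end{lemma}

\section{Splitting Subemulator}\label{sec:sub}
This section defines the dynamic graphs we work with and constructs the subemulator from a family of partitions. The partitions are built in Section~\ref{sec:part}.

\subsection{Splitting Graphs and Padded Partitions}
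\begin{definition}[Splitting graph]
A \emph{splitting graph} is a graph with positive integer weights that undergoes two kinds of updates:
\begin{enumerate}
\item an edge is deleted;
\item a vertex $v$ is \emph{split}: a new vertex $v'$ with \emph{parent} $v$ is created, and a given set of ends is moved from $v$ to $v'$.
\end{enumerate}
Edges keep their identities and weights. The \emph{size} is the number of edges and vertices that ever exist. The \emph{depth} is the depth of the forest formed by the parent relation. The graph is \emph{admissible} if its size is at most $N$, its depth is at most $\log^2N$, and its weights are at most $2^{\log^2N}$.
\end{definition}

In a splitting graph of depth $Q$, every end moves at most $Q$ times. The \emph{ancestor} of a vertex at an earlier time is the first vertex on its parent chain, starting from itself, that existed at that time. The following is immediate from the definition.

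\begin{fact}\label{fac:anc}
At any earlier time, the edges of a current $u$--$v$ path formed a walk between the ancestors of $u$ and $v$.
\end{fact}

A \emph{refining partition} of a splitting graph starts with one cluster containing all vertices, and changes in two ways. A new vertex joins the cluster of its parent. A subset $Z$ of a cluster $C$ may be moved to a new cluster whose \emph{parent} is $C$, while the remainder keeps the name $C$. The \emph{depth} of the partition is the depth of this forest of clusters.

\begin{definition}[Padded family]\label{def:pad}
A family of refining partitions of $H$ is \emph{$(d,h,\alpha)$-padded} if the following hold after initialization and after each update has been processed.
\begin{enumerate}
\item Any two vertices in the same cluster are joined by a path in $H$ with at most $\alpha h$ edges and weight at most $\alpha d$.
\item For every vertex $v$, some cluster of some partition contains $\B_H^{(h)}(v,d)$.
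\end{enumerate}
\end{definition}

\begin{theorem}[Padded partitions]\label{thm:part}
There is a power of two $\alpha=\poly(\log N)$, $\alpha\geq2$, with the following property. Let $H$ be an admissible splitting graph of size $M$ and depth $Q$, and let $d,h\geq1$ be integers with $2hM\leq N$. With high probability, one can explicitly maintain a $(d,h,\alpha)$-padded family of $O(\log N)$ partitions, each of depth at most $Q+J+1$, in total time $\Ot(Mh^3)$.
\end{theorem}

\subsection{Construction of the Subemulator}
Let $H$ be admissible, with size $M$, depth $Q$ and weights at most $W$. Let $b\geq1$ be an integer with $4\alpha bM\leq N$.

\begin{algorithm}[h]
\caption{Splitting Subemulator}\label{alg:sub}
\begin{algorithmic}[1]
\small
\Procedure{Subemulator}{$H,b$}
\For{each power of two $d\in[1,2\alpha NW]$}
\State Maintain a $(d,2b,\alpha)$-padded family. Its clusters are \emph{inner}.
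\State Maintain a $(d,2\alpha b,\alpha)$-padded family. Its clusters are \emph{outer}.
\State For each cluster $C$ of these two families, let $\delta(C)=\alpha d$. We call $d$ its \emph{scale}.
\EndFor
\State The vertices of $H'$ are the clusters of all the partitions.
\State Join clusters $C,C'$ of different partitions by $\lfloor\vol_H(C\cap C')/b\rfloor$ edges of weight $\delta(C)+\delta(C')$.
\State The \emph{leader} $q(v)$ is an inner cluster $C\ni v$ with $\vol_H(C)\geq b$ and smallest $\delta(C)$, if one exists.
\EndProcedure
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:sub} defines the subemulator $H'$. Let $\Pi=\poly(\log N)$ bound the total number of partitions, uniformly over admissible inputs. A cluster that has no edge of $H'$ when it is created will never have one. We do not store such clusters as vertices of $H'$, and they do not count toward its size.

We first bound the size and the cost of $H'$, and then compare its distances with those of $H$.

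\begin{lemma}[Size and update time]\label{lem:size}
There is $\Gamma=\poly(\log N)$ such that $H'$ is a splitting graph of size at most $\Gamma M/b$, depth at most $Q+J+1$ and weights at most $N^2W$. Given the changes to the partitions, it can be maintained in total time $\Ot(M)$.
\end{lemma}
\begin{proof}
Write $\Phi(C,C')=\vol_H(C\cap C')$. We store the nonzero values of $\Phi$ and the volume of each cluster. There are three kinds of events.

A deletion in $H$ decreases some values of $\Phi$, and we delete the surplus edges of $H'$. A split in $H$ changes no value of $\Phi$, since the new vertex joins all clusters of its parent. Finally, suppose $Z$ is moved out of $C$. For each cluster $C'$ of another partition,
\[
\left\lfloor\frac{\Phi(C,C')}{b}\right\rfloor\geq
\left\lfloor\frac{\Phi(Z,C')}{b}\right\rfloor+
\left\lfloor\frac{\Phi(C\setminus Z,C')}{b}\right\rfloor .
\]
So there are enough existing $C$--$C'$ edges to supply both parts. We perform one split of the vertex $C$ of $H'$, moving $\lfloor\Phi(Z,C')/b\rfloor$ of these edges to $Z$ for every $C'$, and delete the surplus. The weights remain correct because $\delta(Z)=\delta(C)$.

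Thus $H'$ is a splitting graph, and its depth is at most the depth $Q'=Q+J+1$ of the partitions. Each of the at most $2M$ ends of $H$ contributes to at most $\binom{\Pi}{2}$ values of $\Phi$, so $H'$ has at most $\Pi^2M/b$ edges. Every stored vertex holds an end when it is created, and each end visits at most $Q'+1$ vertices. The size is therefore at most $(2Q'+3)\Pi^2M/b$. The weights are at most $4\alpha^2NW\leq N^2W$.

In each partition, each vertex and each end of $H$ changes cluster at most $Q'$ times. A change for one end affects $O(\Pi)$ stored values. This gives the time bound.
\end{proof}

\begin{lemma}[Distances]\label{lem:dist}
Let $u\neq v$ be vertices of $H$, and let $\ell=\dist_H(u,v)$.
\begin{enumerate}
\item If a cluster $C$ contains $u$ and $v$, then $\ell\leq\delta(C)$. If both leaders exist, then
\[
\ell\leq\delta(q(u))+\dist_{H'}(q(u),q(v))+\delta(q(v)).
\]
\item If $\ell<\infty$, then at least one of the following holds:
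\begin{enumerate}
\item some cluster $C$ contains $u$ and $v$, and $\delta(C)\leq2\alpha\ell$;
\item both leaders exist, $\delta(q(u)),\delta(q(v))\leq2\alpha\ell$, and $\dist_{H'}(q(u),q(v))\leq16\alpha^2\ell$.
\end{enumerate}
\end{enumerate}
\end{lemma}
\begin{proof}
Any two vertices of a cluster $C$ are at distance at most $\delta(C)$ in $H$. This proves the first assertion of part 1, and the second when $q(u)=q(v)$. Otherwise consider a path $C_0,\dots,C_t$ from $q(u)$ to $q(v)$ in $H'$. Consecutive clusters intersect, so $\ell\leq\sum_j\delta(C_j)$. This sum is at most the weight of the path.

For part 2, let $d^*$ be the smallest power of two with $d^*\geq\ell$. Then $d^*\leq2\ell\leq2NW$, so all scales used below exist. Fix a shortest $u$--$v$ path. If it has at most $2b$ edges, then an inner cluster of scale $d^*$ contains it, and (a) holds.

Otherwise, cut the path into consecutive subpaths $P_1,\dots,P_g$, where $g\geq2$ and each has between $b$ and $2b$ edges. Let $\ell_j$ be the weight of $P_j$. The vertex set of each $P_j$ has volume at least $b$.

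\begin{claim}\label{cla:leader}
The leader $q(u)$ exists and $\delta(q(u))\leq2\alpha\ell$. Some outer cluster $C_0$ with $\delta(C_0)\leq2\alpha^2\ell$ contains both $q(u)$ and $P_1$.
\end{claim}
\begin{proof}
An inner cluster of scale $d^*$ contains $P_1$. It contains $u$ and has volume at least $b$. Hence $q(u)$ exists and has scale at most $d^*$. By the first property in Definition~\ref{def:pad}, $q(u)\subseteq\B_H^{(2\alpha b)}(u,\alpha d^*)$. This ball also contains $P_1$, and it lies in an outer cluster of scale $\alpha d^*$.
\end{proof}

Symmetrically, $q(v)$ exists, $\delta(q(v))\leq2\alpha\ell$, and an outer cluster $C_g$ with $\delta(C_g)\leq2\alpha^2\ell$ contains $q(v)$ and $P_g$. For $1\leq j<g$, the path $P_j\cup P_{j+1}$ has at most $4b\leq2\alpha b$ edges. So it lies in an outer cluster $C_j$ with $\delta(C_j)\leq2\alpha(\ell_j+\ell_{j+1})$.

Consider the sequence $q(u),C_0,C_1,\dots,C_g,q(v)$. The intersections of consecutive terms contain $q(u),P_1,\dots,P_g,q(v)$, respectively, and each of these has volume at least $b$. Distinct clusters that intersect belong to different partitions. Hence consecutive terms are equal or adjacent in $H'$. Each term contributes to at most two edge weights, so
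\[
\dist_{H'}(q(u),q(v))\leq2\left(4\alpha\ell+4\alpha^2\ell+4\alpha\ell\right)\leq16\alpha^2\ell .\qedhere
\]
\end{proof}

\begin{theorem}[Construction of the splitting subemulator]\label{thm:sub}
With high probability, Algorithm~\ref{alg:sub} maintains $H'$ in total time $\Ot(Mb^3)$, the graph $H'$ satisfies Lemma~\ref{lem:size}, and Lemma~\ref{lem:dist} holds after every update. The clusters containing a given vertex, and its leader, can be found in $\poly(\log N)$ time.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:part} to each of the polylogarithmically many families, and use Lemmas~\ref{lem:size} and~\ref{lem:dist}. Each vertex stores its $\Pi$ clusters, and its leader is found by inspecting them.
\end{proof}

\section{Padded Partitions Against an Adaptive Adversary}\label{sec:part}
We now prove Theorem~\ref{thm:part}. Most of the work concerns an unweighted admissible splitting graph $U$ of size $M$ and depth $Q$, and an integer radius $\rho\in[1,N]$. The goal is to cover every ball of radius $\rho$ by a cluster of diameter $\Ot(\rho)$. Set
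\[
p=\frac1{12\rho J},\qquad D=\lceil cp^{-1}\ln N\rceil,\qquad
T=\lceil6D\log(2N)\rceil,\qquad \phi=\frac1{20\zeta T}.
\]

\subsection{Maintaining One Partition}
We use the following form of the Even--Shiloach tree~\cite{es81}. Its proof is in Appendix~\ref{app:es}.

\begin{lemma}[Distance to a shrinking set]\label{lem:es}
Let an unweighted graph with $s$ edges undergo splits and deletions of edges and vertices, with isolated vertices removed immediately. Let $K$ be a vertex set that only shrinks. One can, whenever asked, either report a vertex at distance more than $D$ from $K$ or certify that there is none. The total time is $O(sD)$, plus $O(1)$ per request, update and moved end.
\end{lemma}

Each cluster $C$ is managed separately, using the graph $U[C]$. Two rules deal with isolated vertices. If $U[C]$ has an edge, each isolated vertex of $U[C]$ is immediately moved to a singleton cluster. If $U[C]$ has no edge, this is done to all of its vertices except the oldest.

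The life of a cluster with edges is divided into \emph{epochs}, described in Algorithm~\ref{alg:epoch}. Let $s$ be the number of edges of $U[C]$ at the start of an epoch. As soon as $U[C]$ has fewer than $0.99s$ edges, the epoch is interrupted and a new one begins. Every new cluster with an edge starts its own first epoch. An update \emph{affects} an edge of $U[C]$ if it deletes the edge or moves one of its ends.

\begin{algorithm}[h]
\caption{One Epoch of a Cluster}\label{alg:epoch}
\begin{algorithmic}[1]
\small
\Procedure{Carve}{$C,y$}
\State Draw a fresh integer $r\geq0$ with $\Pr[r\geq j]=(1-p)^j$. If $r>D$, abort the whole algorithm.
\State Move $\B_{U[C]}(y,r)$ from $C$ to a new cluster.
\EndProcedure
\Procedure{Epoch}{$C$}
\State $s\gets|E(U[C])|$, $\tau\gets0$, and $\kappa(e)\gets1$ for each edge $e$ of $U[C]$.
\While{$\tau<T$}
\State Apply Lemma~\ref{lem:dec} to $U[C]$, with every edge $e$ replaced by $\kappa(e)$ parallel copies.
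\If{every part spans fewer than $0.7s$ copies}
\State Double $\kappa(e)$ for each edge $e$ between different parts, and set $\tau\gets\tau+1$. \label{ln:double}
\Else \Comment{Start a \emph{phase}.}
\State Let $X$ be a part spanning at least $0.7s$ copies. Start Lemma~\ref{lem:prune} on the graph it induces.
\State Let $Y$ be the graph of undeleted copies within $X\setminus P$, and $K$ its set of non-isolated vertices.
\Loop
\State While some $y\in C$ has $\dist_{U[C]}(y,K)>D$, call \Call{Carve}{$C,y$}. \label{ln:far}
\State Wait for the next update to $U[C]$. \label{ln:wait}
\State If the sum of $\kappa(e)$ over the affected edges in this phase exceeds $\phi s/100$, end the phase. \label{ln:end}
\State In the pruning algorithm, delete all remaining copies of the affected edges. Update $Y,K$.
\EndLoop
\EndIf
\EndWhile
\State Until the epoch is interrupted, call \Call{Carve}{$C,y$} for an arbitrary $y\in C$. \label{ln:any}
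\EndProcedure
\end{algorithmic}
\end{algorithm}

In line~\ref{ln:end}, an edge is counted once for each update of the phase that affects it. Line~\ref{ln:far} uses Lemma~\ref{lem:es}. An update has been processed when every cluster is either a singleton or waiting in line~\ref{ln:wait}.

In the rest of this subsection we consider the execution up to the first abort or incorrect output of Lemma~\ref{lem:dec}. Volumes are taken in $U[C]$.

\begin{lemma}[Carved clusters are smaller]\label{lem:small}
If $U[C]$ has an edge, a cluster moved out of $C$ has at most $10/11$ as many edges as $U[C]$ had just before the move.
\end{lemma}
\begin{proof}
This is clear for isolated vertices, so consider a call to \textsc{Carve} during an epoch. An edge that has left $U[C]$ keeps its last value of $\kappa$.

\begin{claim}\label{cla:weight}
Throughout the epoch, $\sum_e\kappa(e)\leq1.1s$. Each decomposition has at most $0.1s$ copies between different parts.
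\end{claim}
\begin{proof}
Line~\ref{ln:double} multiplies the sum by at most $1+\zeta\phi=1+1/(20T)$, and is executed at most $T$ times. So the sum is at most $e^{1/20}s\leq1.1s$. The number of copies between parts is at most $1.1\zeta\phi s\leq0.1s$.
\end{proof}

\begin{claim}\label{cla:core}
Whenever line~\ref{ln:far} or line~\ref{ln:wait} is executed, $Y$ is a $\phi/6$-expander whose edges are copies of current edges of $U[C]$, and $\vol(K)\geq s$.
\end{claim}
\begin{proof}
At most $\phi s/100$ copies are deleted from an expander with at least $0.7s$ copies, so Lemma~\ref{lem:prune} applies. The graph $Y$ only loses edges during the phase, so $K$ only shrinks. The edges of $Y$ have not been affected by an update in this phase. Their endpoints have not been carved, because a ball of radius at most $D$ around a vertex chosen in line~\ref{ln:far} avoids $K$. So they are still edges of $U[C]$.

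The graph $Y$ has at least $0.7s-0.01s-0.08s=0.61s$ copies. By Claim~\ref{cla:weight}, $\sum_e(\kappa(e)-1)\leq0.1s$. Hence these copies represent at least $0.51s$ distinct edges, with both ends in $K$.
\end{proof}

\begin{claim}\label{cla:noball}
Once $\tau=T$, every $y\in C$ satisfies $\vol(\B_{U[C]}(y,D))\leq1.8s$ for the rest of the epoch.
\end{claim}
\begin{proof}
Suppose that the set $R$ of ends attached to this ball has size greater than $1.8s$. Consider any of the $T$ executions of line~\ref{ln:double}. At that time, every end in $R$ was an end in $U[C]$, and the ancestor of $y$ was in $C$. Each part spanned fewer than $0.7s$ edges, and at most $0.1s$ edges joined different parts. So each part had volume at most $1.5s$. Consequently at least $|R|/6$ ends of $R$ were outside the part containing the ancestor of $y$.

By averaging, some end $x\in R$ was outside that part in at least $T/6$ executions. Take a current path in $U[C]$ with at most $D$ edges from $y$ to the vertex of $x$. By Fact~\ref{fac:anc}, in each of those executions its edges formed a walk between different parts, so one of them was doubled. Some edge was thus doubled at least $T/(6D)\geq\log(2N)$ times. Its multiplicity is at least $2N>1.1s$, contradicting Claim~\ref{cla:weight}.
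\end{proof}

The total volume of $C$ is at most $2s$. A ball carved in line~\ref{ln:far} avoids $K$, so it has volume at most $s$ by Claim~\ref{cla:core}. A ball carved in line~\ref{ln:any} has volume at most $1.8s$ by Claim~\ref{cla:noball}. In both cases it spans at most $0.9s$ edges, while $U[C]$ has at least $0.99s$ edges.
\end{proof}

\begin{lemma}[Diameter, depth and time]\label{lem:one}
After each update has been processed, every $U[C]$ has diameter $O(\rho\zeta\log^4N)$. The partition has depth at most $Q+J+1$. The total time is $\Ot(M\rho^2)$.
\end{lemma}
\begin{proof}
If $C$ is not a singleton, it is waiting in line~\ref{ln:wait}, so all its vertices are within distance $D$ of $K$. By Claim~\ref{cla:core}, vertices of $K$ are within distance $O(\phi^{-1}\log N)$ of each other. The diameter bound follows from $D=O(\rho\log^2N)$ and $\phi^{-1}=O(\rho\zeta\log^3N)$.

The number of edges in a cluster never increases. By Lemma~\ref{lem:small}, a cluster at depth $J$ has no edges, so its children are singletons. A singleton $\{v\}$ acquires a child only when $v$ is split, and that child is $\{v'\}$ for a child $v'$ of $v$. This can continue for at most $Q$ generations, which proves the depth bound.

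Consider an epoch that starts with $s$ edges. Each edge is affected at most $2Q+1$ times, so by Claim~\ref{cla:weight} the total affected multiplicity is at most $1.1(2Q+1)s$. Each phase except the last uses more than $\phi s/100$ of this amount. So there are $\Ot(1/\phi)$ phases, and at most $T$ other decompositions.

A decomposition and the subsequent pruning cost $\Ot(s/\phi)$. Lemma~\ref{lem:es} costs $O(sD)$ per phase, apart from its charges for individual operations. Carving by breadth-first search costs $O(s)$ over the epoch, since every scanned edge leaves $U[C]$. Thus the epoch costs $\Ot(s\rho^2)$. Reading the updates and moving isolated vertices costs an additional $\Ot(M)$ over the whole execution.

The starting sizes of successive epochs of a cluster decrease by a factor of at least $0.99$ each time. So their sum is at most $100$ times the number of edges the cluster had when it was created. By Lemma~\ref{lem:small}, each edge lies in at most $J$ clusters over time. The sum of $s$ over all epochs of all clusters is therefore at most $100JM$.
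\end{proof}

\subsection{Padding}
Run $\Delta=\lceil c\log N\rceil$ copies of the algorithm on $U$, with independent random bits. Each copy draws at most $N$ radii, and each radius exceeds $D$ with probability at most $N^{-c}$. By Lemma~\ref{lem:one}, there are $N^{O(1)}$ decompositions before the first error. Hence, with high probability, no copy aborts and all decompositions are correct.

\begin{lemma}[Every ball is padded]\label{lem:padding}
With high probability, at all times and for every vertex $v$, the set $\B_U(v,\rho)$ lies in a single cluster in at least one copy.
\end{lemma}
\begin{proof}
Stop the execution at the first abort or incorrect decomposition. The statement is trivial for isolated vertices of $U$. Fix an end $x$. As long as its edge exists, let $A$ denote the current ball of radius $\rho$ in $U$ around the vertex of $x$. Call a copy \emph{intact} if $A$ has been inside a single cluster of that copy at all times so far. Initially every copy is intact.

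An update to $U$ preserves intactness. Indeed, by Fact~\ref{fac:anc} the ancestors of the new ball's vertices lie in the old ball, and a new vertex joins the cluster of its parent. Moving an isolated vertex of $U[C]$ also preserves intactness, because $U[A]$ is connected and contains an edge.

Now suppose that an intact copy calls $\textsc{Carve}(C,y)$ with $A\subseteq C$. Let $a=\dist_{U[C]}(y,A)$, which is determined before $r$ is drawn. If $r<a$, the carved ball misses $A$. If $r\geq a$, call this a \emph{trial}. Any two vertices of $A$ are within distance $2\rho$ in $U[A]$. So if $r\geq a+2\rho$, all of $A$ moves to the new cluster and the copy stays intact. Call the trial \emph{bad} if $r<a+2\rho$. Conditioned on the entire past and on $r\geq a$, a trial is bad with probability
\[
1-(1-p)^{2\rho}\leq2\rho p=\frac1{6J}.
\]

In each copy, count trials only up to the first bad one. Every earlier trial reduces the number of edges in the cluster containing $A$ by a factor $10/11$ or better, by Lemma~\ref{lem:small}. That cluster still contains the edge of $x$. So each copy contributes at most $J$ trials.

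List the at most $\Delta J$ counted trials in order of time. If no copy is intact, then $\Delta$ of them are bad. By the conditional bound above, any prescribed $\Delta$ positions in the list are all bad with probability at most $(6J)^{-\Delta}$, whatever the adversary does. The probability that no copy is intact is therefore at most
\[
\binom{\Delta J}{\Delta}(6J)^{-\Delta}\leq(e/6)^\Delta\leq N^{-c}.
\]
A union bound over the at most $2N$ ends finishes the proof.
\end{proof}

\subsection{Weighted Graphs}
\begin{proof}[Proof of Theorem~\ref{thm:part}]
Obtain $U$ from $H$ by discarding edges of weight greater than $d$ and replacing each other edge $e$ by a path of $\lceil hw(e)/d\rceil\leq h$ unit edges. A deletion in $H$ deletes the corresponding unit edges. A split in $H$ is a split in $U$. So $U$ is a splitting graph of size at most $2hM$ and depth $Q$.

Run the $\Delta$ copies with $\rho=2h$, and restrict their clusters to the vertices of $H$. A path of $H$ with at most $h$ edges and weight at most $d$ becomes a path with at most $2h$ unit edges. Lemma~\ref{lem:padding} therefore gives the second property of Definition~\ref{def:pad}.

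Choose a power of two $\alpha=O(\zeta\log^4N)$, $\alpha\geq2$, such that the diameter in Lemma~\ref{lem:one} is at most $\alpha\rho/2=\alpha h$. A path of at most $\alpha h$ unit edges between vertices of $H$ corresponds to a path in $H$ with at most $\alpha h$ edges and weight at most $\alpha h\cdot d/h=\alpha d$. This is the first property. Lemma~\ref{lem:one} gives the depth bound and total time $\Ot(hM\cdot h^2)$.
\end{proof}

\section{Decremental Distance Oracle}
We now stack the subemulators, with parameters growing doubly exponentially as in~\cite{asz20}. The input $G$ is a splitting graph of depth $0$ and size $M_0=n+m\leq\min\{3m,n^2\}$. Let $\Gamma$ be as in Lemma~\ref{lem:size}.

\begin{algorithm}[h]
\caption{Decremental Distance Oracle}\label{alg:oracle}
\begin{algorithmic}[1]
\small
\Procedure{Maintain}{$G,k$}
\State $H_0\gets G$ and $b_0\gets\lceil\max\{\Gamma^2,2^{15},m^{1/(3k)}\}\rceil$.
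\State Let $b_{i+1}=\lfloor b_i^{7/6}\rfloor$, and let $L$ be the first index with $b_L>2M_0$.
\State For $i=0,\dots,L$, maintain $H_{i+1}=\textsc{Subemulator}(H_i,b_i)$, with leader map $q_i$.
\State After each deletion, process the levels in increasing order, passing on the resulting updates.
\EndProcedure
\Procedure{Query}{$i,u,v$}
\State If $u=v$, return $0$. If $u$ or $v$ is not stored in $H_i$, return $\infty$.
\State $z\gets\min\{\delta(C): C\text{ is a cluster of }H_i\text{ containing }u\text{ and }v\}$, or $\infty$ if there is none.
\If{$q_i(u)$ and $q_i(v)$ exist}
\State $z\gets\min\{z,\ \delta(q_i(u))+\textsc{Query}(i+1,q_i(u),q_i(v))+\delta(q_i(v))\}$.
\EndIf
\State Return $z$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Properties of the hierarchy]\label{lem:hier}
We have $L=O(\log k)$. With high probability, for every $i\leq L$, the pair $(H_i,b_i)$ satisfies the hypotheses of Theorem~\ref{thm:sub}, and the size $M_i$ of $H_i$ satisfies $M_ib_i^3\leq M_0b_0^3$.
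\end{lemma}
\begin{proof}
Since $b_i\geq2^{15}$, we have $b_{i+1}\geq b_i^{7/6}/2\geq b_i^{1.1}$. Thus $b_i\geq m^{1.1^i/(3k)}$, which exceeds $2M_0$ once $1.1^i\geq6k$. Hence $L=O(\log k)=O(\log\log n)$. Also $b_i\leq\max\{b_0,(2M_0)^{7/6}\}\leq n^3$ for $i\leq L$.

We proceed by induction on $i$. Lemma~\ref{lem:size} and $b_i\geq\Gamma^2$ give $M_{i+1}\leq M_i/\sqrt{b_i}$. Therefore
\[
M_{i+1}b_{i+1}^3\leq M_i\,b_i^{-1/2}\,b_i^{7/2}=M_ib_i^3 .
\]
In particular $M_i\leq n^2$, so $4\alpha b_iM_i\leq N$. The depth of $H_i$ is at most $i(J+1)$, and its weights are at most $N^{2i}\poly(n)$. As $i=O(\log\log n)$, the graph $H_i$ is admissible.

The updates to $H_i$ depend on the adversary and on the random choices at earlier levels, but not on random bits that have yet to be drawn. So Theorem~\ref{thm:sub} applies at every level, and we take a union bound over the levels.
\end{proof}

\begin{lemma}[Correctness of queries]\label{lem:query}
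Suppose the guarantees of Theorem~\ref{thm:sub} hold at all levels. For every $i\leq L$ and all vertices $u,v$ of $H_i$,
\[
\dist_{H_i}(u,v)\leq\textsc{Query}(i,u,v)\leq(18\alpha^2)^{L-i+1}\dist_{H_i}(u,v).
\]
\end{lemma}
\begin{proof}
The cases $u=v$ and of an unstored, hence isolated, vertex are immediate. For the others we use downward induction on $i$. The total volume of $H_L$ is at most $2M_0<b_L$, so no vertex of $H_L$ has a leader, and the recursion stops at level $L$.

The lower bound follows from the first part of Lemma~\ref{lem:dist} and the induction hypothesis. For the upper bound, let $\ell=\dist_{H_i}(u,v)<\infty$ and apply the second part of that lemma. In case (a), the answer is at most $2\alpha\ell$. In case (b), which requires $i<L$, it is at most
\[
4\alpha\ell+(18\alpha^2)^{L-i}\cdot16\alpha^2\ell\leq(18\alpha^2)^{L-i+1}\ell .\qedhere
\]
\end{proof}

\begin{theorem}[Decremental distance oracle]\label{thm:oracle}
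Let $k\in[2,\log n]$. With high probability, against an adversary that sees all past random choices, Algorithm~\ref{alg:oracle} has total update time $\Ot(m^{1+1/k})$, and after every deletion
\[
\dist_G(u,v)\leq\textsc{Query}(0,u,v)\leq(\log n)^{O(\log k)}\dist_G(u,v)\qquad\text{for all }u,v.
\]
Each query takes $\poly(\log n)$ time.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:sub} and Lemma~\ref{lem:hier}, the total time is
\[
\sum_{i=0}^L\Ot(M_ib_i^3)=\Ot(M_0b_0^3)=\Ot(m^{1+1/k}).
\]
The stretch follows from Lemma~\ref{lem:query}, since $\alpha=\poly(\log n)$ and $L=O(\log k)$. A query inspects $O(\Pi)$ clusters at each of at most $L+1$ levels. Queries use no randomness and do not change the data structure, so the guarantee holds for any number of them.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:es}}\label{app:es}
\begin{proof}
Keep an integer label $\lambda(v)$ for each vertex, initially $0$. A new vertex inherits the label of its parent. A vertex is \emph{supported} if it is in $K$ or has a neighbor with a smaller label. On a request, repeatedly choose an unsupported vertex. If its label is $D+1$, report it and stop. Otherwise increase its label by one. If all vertices become supported and some vertex has label $D+1$, report that vertex.

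Vertices of $K$ always have label $0$, since $K$ only shrinks. Labels of adjacent vertices always differ by at most one. Indeed, a label is increased only when no neighbor has a smaller label, and a split does not change the label at either end of an edge. These two facts imply $\lambda(v)\leq\dist(v,K)$, so every reported vertex is at distance more than $D$ from $K$. If nothing is reported, all vertices are supported and have labels at most $D$. Following edges to smaller labels then leads from any vertex to $K$ in at most $D$ steps.

Each vertex keeps the number of its edges leading to smaller labels. We also keep lists of the unsupported vertices and of the vertices with label $D+1$. Increasing a label takes time proportional to the degree of the vertex, which we charge to its ends. The label at an end never decreases, even when the end moves, so each end is charged at most $D+1$ times. All other work is constant per request, update, moved end and deleted edge.
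\end{proof}

\end{document}
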